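\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
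\newcommand{\intsigma}{\mathring{\Sigma}}
\newcommand{\oH}{\mathring{\mathrm{H}}^1}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hol}{\operatorname{Hol}}
\allowdisplaybreaks

\begin{document}

\title[The Palais--Smale Condition for Singular Toda Systems]
{The Palais--Smale Condition for Singular Toda Systems\\ on Compact Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy functional of a singular Toda system with a linear term on a compact surface, with or without boundary, for an arbitrary simple Lie algebra. We prove that the Palais--Smale condition holds whenever the parameters avoid an explicit family of hyperplanes determined by the Weyl group, and that no hyperplane can be removed from this family. In rank one the result is a necessary and sufficient condition. In particular, the classical mean field functional on a closed surface satisfies the Palais--Smale condition exactly when its parameter is not a multiple of $8\pi$. The proof combines a holonomy estimate for approximate solutions with a sharp lower bound for the energy along rays.
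\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a compact connected surface of unit area, whose boundary is smooth and may be empty. This paper is concerned with the variational structure of the singular Toda system
\begin{equation}\label{eq:toda}
\begin{cases}
\displaystyle -\Delta_g u_i+\beta u_i=\sum_{j=1}^N a_{ij}\rho_j\left(\frac{V_je^{u_j}}{\int_\Sigma V_je^{u_j}\,dv_g}-1\right)&\text{in }\intsigma,\\[2mm]
\pa_{\nu_g}u_i=0&\text{on }\pa\Sigma,
\end{cases}
\qquad i=1,\dots,N.
\end{equation}
Here $A=(a_{ij})$ is the Cartan matrix of a complex simple Lie algebra of rank $N\ge1$, and $\rho=(\rho_1,\dots,\rho_N)\in\R^N_{>0}$. The unknowns belong to the space $\oH$ of $H^1$ functions with zero mean. We always assume that $-\beta\in\R$ is not a Neumann eigenvalue of $-\Delta_g$ on $\oH$.

To describe the potentials, put
\[
\varrho(x)=4\pi\ \text{ for }x\in\intsigma,\qquad \varrho(x)=2\pi\ \text{ for }x\in\pa\Sigma,\qquad \varrho_0=\min_\Sigma\varrho .
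\]
Let $G(\cdot,p)$ be the solution with zero mean of $(-\Delta_g+\beta)G(\cdot,p)=\delta_p-1$ with the Neumann condition. We take
\[
V_i=h_i\exp\Big(-\sum_{p\in\cQ}\varrho(p)\gamma_i(p)G(\cdot,p)\Big),
\]
where $h_i$ is smooth and positive, $\cQ\subset\Sigma$ is a finite set which may meet $\pa\Sigma$, and $\gamma_i(p)>-1$. Thus $V_i\simeq d_g(\cdot,p)^{2\gamma_i(p)}$ near $p\in\cQ$. We set $\gamma_i(x)=0$ for $x\notin\cQ$.

Choose $d_i>0$ with $d_ia_{ij}=d_ja_{ji}$. Then $(\xi,\zeta)_A=\sum_{i,j}d_ia_{ij}\xi_i\zeta_j$ is a scalar product on $\R^N$, whose norm we denote by $|\cdot|_A$. The solutions of \eqref{eq:toda} are the critical points in $\cH=(\oH)^N$ of the $C^1$ functional
\[
J_{\beta,\rho}(u)=\frac12\int_\Sigma\Big(|\nabla A^{-1}u|_A^2+\beta|A^{-1}u|_A^2\Big)dv_g-\sum_{i=1}^Nd_i\rho_i\log\int_\Sigma V_ie^{u_i}\,dv_g .
\]
For $SU(3)$ this is the functional studied by Hu, Jevnikar and Moon \cite{HJM}. For $N=1$ it is the functional of the mean field equation and of the stationary Keller--Segel system \cite{Bat}.

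Recall that $J_{\beta,\rho}$ satisfies the \emph{Palais--Smale condition} if every sequence along which $J_{\beta,\rho}$ is bounded and $J'_{\beta,\rho}\to0$ has a convergent subsequence. Beyond the coercive range, the variational theory of \eqref{eq:toda} has been developed without this condition. Since the papers of Struwe and Tarantello \cite{ST} and of Ding, Jost, Li and Wang \cite{DJLW}, one first solves the problem for almost every parameter by Struwe's monotonicity trick \cite{St}, and then passes to the limit by a compactness theorem for \emph{exact} solutions. See \cite{Dj,Bat} for scalar equations, and \cite{MR,BJMR,JKM,HJM} for systems. Lucia's deformation lemma \cite{Lu}, used for Morse theory in \cite{Mal}, also depends on the compactness of exact solutions.

Much is known about exact solutions. Their blow-up analysis goes back to \cite{BrM,LiS,BT} for $N=1$, and was carried out for Toda systems in \cite{JLW,LWZ,BMan,LWYZ,LYZ,Nie}. For $SU(3)$, the Leray--Schauder degree has recently been computed, on closed surfaces in \cite{LLWYZ1,LLWYZ2} and on surfaces with boundary in \cite{HWZ}. Palais--Smale sequences are less well understood. For $N=1$, their concentration was studied by Ohtsuka and Suzuki \cite{OS}, and Malizia \cite{Mz} proved compactness under an additional bound on the Morse index. The validity of the Palais--Smale condition is recorded as unknown in \cite[Section 4]{HJM}. To our knowledge, it has been open even for the regular mean field equation.

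We show that the condition does hold, and we identify the exceptional hyperplanes. Let $H_1,\dots,H_N$ be the standard basis of $\R^N$. The Weyl group $W$ is generated by the reflections $\zeta\mapsto\zeta-(A\zeta)_iH_i$, which preserve $|\cdot|_A$ and $\Z^N$. For $x\in\Sigma$, define $\mu_x\in\R^N$ by
\[
(A\mu_x)_i=1+\gamma_i(x),\qquad i=1,\dots,N.
\]
The vectors $\mu_x-w\mu_x$, $w\in W$, have non-negative components, and they belong to $\Z^N$ if $x\notin\cQ$. Set
\begin{gather*}
\Gamma_i=\Big\{\varrho_0m+\sum_{p\in\cQ}\varrho(p)\,(\mu_p-w_p\mu_p)_i:\ m\in\N_0,\ w_p\in W\Big\},\\
\Gamma=\{\rho\in\R^N_{>0}:\ \rho_i\in\Gamma_i\text{ for some }i\}.
\end{gather*}
Each $\Gamma_i$ is discrete, and $\Gamma_i=\varrho_0\N_0$ when $\cQ=\emptyset$. Sets of this shape occur in the a priori estimates of \cite{LWYZ,LYZ}. For $SU(3)$, with $a=1+\gamma_1(p)$ and $b=1+\gamma_2(p)$, the vectors $\mu_p-w\mu_p$ are
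\[
(0,0),\quad(a,0),\quad(0,b),\quad(a,a+b),\quad(a+b,b),\quad(a+b,a+b).
\]
Hence $\Gamma$ is contained in the critical set used in \cite{HJM}.

\begin{theorem}\label{thm:PS}
Let $\rho\in\R^N_{>0}\setminus\Gamma$, let $\rho^k\to\rho$, and let $u^k\in\cH$ satisfy $J'_{\beta,\rho^k}(u^k)\to0$ in $\cH^*$. Assume that either $\sup_kJ_{\beta,\rho^k}(u^k)<+\infty$ or $\cQ=\emptyset$. Then a subsequence of $u^k$ converges strongly in $\cH$ to a solution of \eqref{eq:toda}.

In particular, $J_{\beta,\rho}$ satisfies the Palais--Smale condition for every $\rho\in\R^N_{>0}\setminus\Gamma$.
\end{theorem}

Consequently the classical deformation lemmas, and with them min-max, Morse and Lusternik--Schnirelmann theory, apply directly to $J_{\beta,\rho}$. For example, the Palais--Smale sequences produced by the min-max schemes of \cite{BJMR,HJM} are themselves precompact.

Our second result shows that every hyperplane in $\Gamma$ is needed.

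\begin{theorem}\label{thm:sharp}
Let $X\subset\Sigma$ be finite and let $w_x\in W$ for $x\in X$. If
\[
\rho=\sum_{x\in X}\varrho(x)(\mu_x-w_x\mu_x)
\]
has positive components, then $J_{\beta,\rho}$ has a Palais--Smale sequence which is unbounded in $\cH$. In particular, for each $i$ and each $c\in\Gamma_i\setminus\{0\}$, the hyperplane $\{\rho_i=c\}$ contains points of $\R^N_{>0}$ at which the Palais--Smale condition fails.
\end{theorem}

For $N\ge2$ we do not claim that the condition fails at every point of $\Gamma$. For $N=1$, with $\lambda=2\rho_1$, the two theorems give a complete answer.

\begin{corollary}\label{cor:MF}
Let $\lambda>0$. The functional
\[
u\mapsto\frac12\int_\Sigma\big(|\nabla u|_g^2+\beta u^2\big)dv_g-\lambda\log\int_\Sigma V_1e^u\,dv_g,\qquad u\in\oH,
\]
satisfies the Palais--Smale condition if and only if
\[
\lambda\notin\Big\{2\varrho_0m+2\sum_{p\in\cQ'}\varrho(p)(1+\gamma_1(p)):\ m\in\N_0,\ \cQ'\subset\cQ\Big\}.
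\]
Without singular points, this reads $\lambda\notin8\pi\N$ if $\pa\Sigma=\emptyset$, and $\lambda\notin4\pi\N$ if $\pa\Sigma\ne\emptyset$.
\end{corollary}

There are two difficulties in the proof. First, a Palais--Smale sequence solves a Toda system with potentials $V_ie^{\phi_i^k}$, where $\phi^k\to0$ only in $H^1$. These factors are not uniformly bounded, and the local Pohozaev identity is lost. We use instead the zero-curvature form of the Toda system \cite{LeS}, whose holonomy or monodromy has been applied to exact solutions in \cite{JW,LWYZ,LYZ}. For an approximate solution the connection is no longer flat, but the $L^1$ norm of its curvature is controlled by $\|J'_{\beta,\rho}\|$. This determines the local masses modulo integers.

The second difficulty is caused by the singular points. Near them, approximate solutions can blow up in ways that exact solutions cannot. Indeed, Theorem \ref{thm:PS} is false without the energy bound; see Remark \ref{rem:energy}. We therefore prove a lower bound for the Dirichlet energy near a singular point, in which the constant is read off from parallel transport along rays. It shows that blow-up with $\rho\notin\Gamma$ forces $J_{\beta,\rho}\to+\infty$. An improved inequality of a related kind, based on vanishing moments, was obtained in the scalar case in \cite{BM}.

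\medskip

Section \ref{sec:2} contains the blow-up analysis of approximate solutions. In Section \ref{sec:3} we prove the energy bound and Theorem \ref{thm:PS}. Section \ref{sec:4} is devoted to Theorem \ref{thm:sharp}.

\medskip

{\bf Notations.} We write $\N_0=\N\cup\{0\}$, $\ii=\sqrt{-1}$, and $\B_r$ for the disc of radius $r$ centered at $0\in\R^2=\mathbb C$. Constants $C$ are independent of $k$ and may change from line to line. We pass to subsequences without relabelling, and we often omit the index $k$.

\section{Blow-up analysis}\label{sec:2}

In this section $\rho^k\to\rho\in\R^N_{>0}$ and $J'_{\beta,\rho^k}(u^k)\to0$. No other assumption is made on $\rho$ or on the energy. Since $J_{\beta,\rho^k}$ is of class $C^1$, we may assume by density that each $u^k$ is smooth on $\Sigma$.

We use the standard estimates
\begin{equation}\label{eq:green}
|G(x,p)|\le C\big(1+|\log d_g(x,p)|\big),\qquad \sup_{p}\|G(\cdot,p)\|_{W^{1,q}(\Sigma)}<\infty\quad(1\le q<2),
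\end{equation}
see \cite[Lemma 2.1]{HJM}. We also use Trudinger's inequality: if $\psi$ is bounded in $H^1$, then $e^{|\psi|}$ is bounded in every $L^s$, $s<\infty$. Define
\[
Z^k_i=\frac1{\rho^k_i}\int_\Sigma V_ie^{u^k_i}dv_g,\qquad f^k_i=\frac{V_ie^{u^k_i}}{Z^k_i},\qquad v^k_i=\int_\Sigma G(\cdot,p)f^k_i(p)\,dv_g(p),\qquad \phi^k=u^k-Av^k.
\]
Jensen's inequality gives $Z_i^k\ge 1/C$. Since $(-\Delta_g+\beta)v_i=f_i-\rho_i$, we have, for $\psi\in\cH$,
\[
J'_{\beta,\rho^k}(u^k)\psi=\sum_id_i\int_\Sigma\Big(\langle\nabla(A^{-1}\phi^k)_i,\nabla\psi_i\rangle_g+\beta(A^{-1}\phi^k)_i\psi_i\Big)dv_g .
\]
The operator $-\Delta_g+\beta$ is an isomorphism from $\oH$ onto its dual. Together with \eqref{eq:green}, this gives
\begin{equation}\label{eq:basic}
\|\phi^k\|_{H^1}\to0,\qquad \|v^k\|_{W^{1,q}}\le C_q\quad(q<2),\qquad\|u^k\|_{L^2}+\|v^k\|_{L^2}\le C.
\end{equation}
We may assume that $f_i^k\,dv_g\rightharpoonup\fm_i$ in the sense of measures. The normalized local masses and the blow-up set are
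\[
\sigma_i(x)=\frac{\fm_i(\{x\})}{\varrho(x)},\qquad\cS=\{x\in\Sigma:\sigma(x)\ne0\}.
\]

The first lemma follows the argument of Brezis and Merle \cite{BrM}.

\begin{lemma}\label{lem:BM}
\begin{itemize}
\item[(a)] There is $q>1$ such that every $x\notin\cS$ has a neighborhood on which all $V_ie^{u_i^k}$ are bounded in $L^q$.
\item[(b)] If $Z^k_i\to\infty$, then $\rho_i=\sum_{x\in\cS}\varrho(x)\sigma_i(x)$.
\item[(c)] If $\cS=\emptyset$, or if $u^k$ is bounded in $\cH$, then a subsequence converges in $\cH$ to a solution of \eqref{eq:toda}.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Given $\delta>0$, there is a ball $U$ centered at $x$ with $\int_Uf_j^k\le\delta$ for all $j$ and all large $k$. On a smaller ball, \eqref{eq:green} gives
\[
|v_j^k|\le C_U+C\int_U|\log d_g(\cdot,p)|f_j^k(p)\,dv_g(p).
\]
By Jensen's inequality, $e^{|v_j^k|}$ is bounded in $L^s$ on that ball when $Cs\delta<2$. Moreover $e^{|\phi^k_i|}$ is bounded in every $L^s$, and $V_i\in L^{q_0}$ for some $q_0>1$. H\"older's inequality gives the claim for any $q\in(1,q_0)$.

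(b) By (a), every point outside $\cS$ has an $\fm_i$-null neighborhood. Hence $\fm_i$ is carried by the countable set $\cS$.

(c) In both cases $f^k$ is bounded in $L^q(\Sigma)$ for some $q>1$, by (a) or by Trudinger's inequality. Thus $v^k$ is bounded in $W^{2,q}$ and precompact in $H^1$. Then $u^k=Av^k+\phi^k$ is precompact in $\cH$, and its limits are critical points of $J_{\beta,\rho}$.
\end{proof}

We now fix $x\in\Sigma$ and write $\mu=\mu_x$, $\sigma=\sigma(x)$, $\gamma_j=\gamma_j(x)$. Take an isothermal coordinate $z$ centered at $x$, with $g=e^\varphi|dz|^2$, whose domain contains no point of $\cQ\setminus\{x\}$. If $x\in\pa\Sigma$, we take a boundary isothermal coordinate onto a half-disc \cite{YZ} and extend all functions evenly. In both cases we work on a full disc $\B_{r_0}$, where
\begin{equation}\label{eq:local}
\sff_j:=e^\varphi f_j=\frac{|z|^{2\gamma_j}e^{b_j+u_j}}{Z_j},\qquad-\Delta v_j=\sff_j-R_j,\qquad R_j:=e^\varphi(\rho^k_j+\beta v_j).
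\end{equation}
Here $R_j$ is bounded in $L^2$, and $b_j$ is a Lipschitz function independent of $k$. Indeed, the Laplacian of $\varrho(x)G(\cdot,x)+2\log|z|$ belongs to every $L^s$. The weak limit of $\sff^k_j$ has an atom of mass $4\pi\sigma_j$ at the origin.

Write $z=e^{s+\ii\theta}$, and introduce the $\R^N$-valued functions $y$ and $q$ by
\[
y_j=\tfrac12\log(|z|^2\sff_j),\qquad q=s\mu+\tfrac12v .
\]
Then $e^{2y_j}ds\,d\theta$ is the measure with density $\sff_j$, and \eqref{eq:local} becomes
\begin{gather}
2y_j=2(1+\gamma_j)s+u_j+b_j-\log Z_j,\label{eq:y}\\
2(y-Aq)_j=\phi_j+b_j-\log Z_j,\qquad(\pa_s^2+\pa_\theta^2)q_j+\tfrac12e^{2y_j}=\tfrac12|z|^2R_j.\label{eq:cyl}
\end{gather}
For fixed $k$, the function $y$ is locally Lipschitz and $q$ is $C^2$. Also $\sff_j\le C_k|z|^{2\gamma_j}$ with $\gamma_j>-1$. So, again for fixed $k$,
\begin{equation}\label{eq:center}
e^{y_j}\to0\quad\text{and}\quad\pa_sq\to\mu\qquad\text{as }s\to-\infty,\text{ uniformly in }\theta.
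\end{equation}

We recall some standard Lie theory; see \cite{Kn}. Let $\mathfrak g$ be the complex simple Lie algebra with Chevalley generators $E_j,F_j,H_j$ such that, identifying $\zeta\in\R^N$ with $\sum\zeta_jH_j$,
\[
[\zeta,E_j]=(A\zeta)_jE_j,\qquad[\zeta,F_j]=-(A\zeta)_jF_j,\qquad[E_j,F_l]=\delta_{jl}H_j .
\]
Let $\mathfrak k$ be the compact real form containing $\ii H_j$, $E_j-F_j$ and $\ii(E_j+F_j)$. Let $\K$ be the simply connected compact group with Lie algebra $\mathfrak k$. We realize $\K$ as a group of unitary matrices and denote the operator norm by $\|\cdot\|$. For $\zeta\in\R^N$,
\begin{equation}\label{eq:lie}
\exp(2\pi\ii\zeta)=I\iff\zeta\in\Z^N,\qquad\text{and}\qquad\Ad(\K)\zeta\cap\R^N=W\zeta .
\end{equation}
The form $(\cdot,\cdot)_A$ extends to an invariant bilinear form on $\mathfrak g$, which is positive definite on $\ii\mathfrak k$. Let $\Pi:\ii\mathfrak k\to\R^N$ be the orthogonal projection.

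To $u^k$ we associate the $\mathfrak k$-valued connection $X\,ds+Y\,d\theta$, where
\[
X=-\ii\,\pa_\theta q+\frac12\sum_je^{y_j}(E_j-F_j),\qquad Y=\ii\,\pa_sq+\frac\ii2\sum_je^{y_j}(E_j+F_j).
\]

\begin{lemma}\label{lem:curv}
The curvature $\Omega=\pa_sY-\pa_\theta X+[X,Y]$ satisfies, for $r<r_0$,
\[
\int_{-\infty}^{\log r}\!\!\int_0^{2\pi}\|\Omega\|\,d\theta\,ds\le C\big(r+\|\phi^k\|_{H^1}\big).
\]
\end{lemma}

\begin{proof}
In $[X,Y]$, the terms $[E_j,E_l]$ and $[F_j,F_l]$ cancel by antisymmetry, so that
\[
[X,Y]=\frac\ii2\sum_je^{2y_j}H_j+\frac12\sum_je^{y_j}\Big((A\pa_\theta q)_j(E_j-F_j)-\ii(A\pa_sq)_j(E_j+F_j)\Big).
\]
Therefore
\begin{align*}
\Omega={}&\ii\sum_j\Big((\pa_s^2+\pa_\theta^2)q_j+\tfrac12e^{2y_j}\Big)H_j\\
&+\frac12\sum_je^{y_j}\Big(\ii\,\pa_s(y-Aq)_j\,(E_j+F_j)-\pa_\theta(y-Aq)_j\,(E_j-F_j)\Big).
\end{align*}
By \eqref{eq:cyl} and the Cauchy--Schwarz inequality, the integral of $\|\Omega\|$ is at most
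\[
C\sum_j\int_{\B_r}|R_j|+C\sum_j\Big(\int_{\B_r}\sff_j\Big)^{1/2}\|\nabla(\phi_j+b_j)\|_{L^2(\B_r)} .
\]
The masses are bounded, $R_j$ is bounded in $L^2$, and $b_j$ is Lipschitz. This gives the estimate.
\end{proof}

Given $s_1<s_2$, let $P(s,\theta)\in\K$ be the parallel transport along rays, and use it to transport $\mu$:
\begin{equation}\label{eq:P}
\pa_sP=-XP,\qquad P(s_1,\theta)=I,\qquad\eta=P\mu P^{-1}\in\Ad(\K)\mu .
\end{equation}

\begin{lemma}\label{lem:hol}
Let $L_k\to+\infty$ be any sequence. There are $s_1^k<s_2^k$, with $s_2^k\to-\infty$, such that
\begin{gather}
\sup_\theta\big\|\exp\big(2\pi\ii\,\eta^k(s_2^k,\theta)\big)-\exp\big(2\pi\ii(\mu-\sigma)\big)\big\|\to0,\label{eq:hol}\\
\int_0^{2\pi}\big|2y^k_j(s_2^k,\theta)+\log Z_j^k\big|\,d\theta=o(L_k),\qquad j=1,\dots,N.\label{eq:trace}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1. Choice of the circles.} Let $\omega(r)$ be the total mass of $\overline{\B_r}\setminus\{0\}$ for the weak limits of the $\sff^k_j$. Then $\omega(r)\to0$ as $r\to0$. Fix $r$. By \eqref{eq:basic} and \eqref{eq:y}, the functions $2y_j+\log Z_j$ are bounded in $L^1$ on $\{\log r-1<s<\log r\}$. By Chebyshev's inequality, for all large $k$ there is $s\in(\log r-1,\log r)$ with
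\[
\sum_j\int_0^{2\pi}e^{2y_j(s,\theta)}d\theta\le3(\omega(r)+r),\qquad\sum_j\int_0^{2\pi}|2y_j(s,\theta)+\log Z_j|\,d\theta\le C(r).
\]
For large $k$ we also have $|\int_{\B_{e^s}}\sff_j-4\pi\sigma_j|\le\omega(r)+r$. Letting $r=r_k\to0$ slowly enough, we obtain $s_2=s_2^k\to-\infty$ satisfying \eqref{eq:trace} and
\begin{equation}\label{eq:outer}
\int_0^{2\pi}e^{y_j(s_2,\theta)}d\theta\to0,\qquad\int_0^{2\pi}\pa_sq(s_2,\theta)\,d\theta=2\pi\mu+\frac12\int_{\B_{e^{s_2}}}\Delta v\to2\pi(\mu-\sigma).
\end{equation}
By \eqref{eq:center}, we can then choose $s_1=s_1^k<s_2^k$ with $\sup_\theta\|Y(s_1,\theta)-\ii\mu\|\to0$.

\emph{Step 2. Comparison of holonomies.} For a $\mathfrak k$-valued function $Y_1$ on the circle, let $\Hol_\theta(Y_1)=\Psi_1(\theta+2\pi)$, where $\Psi_1'=-Y_1\Psi_1$ and $\Psi_1(\theta)=I$. For two such functions we have $(\Psi_2^{-1}\Psi_1)'=\Psi_2^{-1}(Y_2-Y_1)\Psi_1$, and the $\Psi_l$ are unitary. Hence
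\begin{equation}\label{eq:L1}
\|\Hol_\theta(Y_1)-\Hol_\theta(Y_2)\|\le\int_0^{2\pi}\|Y_1-Y_2\| .
\end{equation}
We compare $Y(s_1,\cdot)$ with $\ii\mu$, and $Y(s_2,\cdot)$ with $\ii\,\pa_sq(s_2,\cdot)$, whose values commute. By \eqref{eq:outer}, uniformly in $\theta$,
\begin{equation}\label{eq:ends}
\Hol_\theta(Y(s_1,\cdot))=e^{-2\pi\ii\mu}+o(1),\qquad\Hol_\theta(Y(s_2,\cdot))=e^{-2\pi\ii(\mu-\sigma)}+o(1).
\end{equation}
Next put $\widetilde Y=P^{-1}YP+P^{-1}\pa_\theta P$. Then $\widetilde Y=Y$ at $s=s_1$, and
\[
\pa_s\widetilde Y=P^{-1}\Omega P,\qquad\Hol_\theta(Y(s,\cdot))=P(s,\theta)\Hol_\theta(\widetilde Y(s,\cdot))P(s,\theta)^{-1}.
\]
Thus \eqref{eq:L1} gives
\[
\big\|\Hol_\theta(Y(s_2,\cdot))-P(s_2,\theta)\Hol_\theta(Y(s_1,\cdot))P(s_2,\theta)^{-1}\big\|\le\int_{s_1}^{s_2}\!\!\int_0^{2\pi}\|\Omega\|.
\]
This computation is valid for smooth $X,Y$. The inequality extends to Lipschitz $X,Y$ by mollification, under which $X,Y$ converge uniformly and $\Omega$ converges in $L^1$. Its right-hand side tends to zero by Lemma \ref{lem:curv}. Inserting \eqref{eq:ends} and taking inverses, we obtain \eqref{eq:hol}.
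\end{proof}

We now describe the possible limits of $\eta^k(s_2^k,\theta)$. Define
\begin{gather*}
\cO_x=\{\eta\in\Ad(\K)\mu:\ \exp(2\pi\ii\eta)=\exp(2\pi\ii(\mu-\sigma))\},\\
\cW_x=\{w\in W:\ \sigma-(\mu-w\mu)\in\Z^N\}.
\end{gather*}
The second assertion below is a form of Kostant's convexity theorem \cite{Ko}; we include the short proof.

\begin{proposition}\label{prop:quant}
For every $x\in\Sigma$ the set $\cW_x$ is not empty, and
\begin{equation}\label{eq:convex}
\max_{\eta\in\cO_x}(\zeta,\eta)_A=\max_{w\in\cW_x}(\zeta,w\mu)_A\qquad\text{for all }\zeta\in\R^N.
\end{equation}
In particular, $\sigma(x)\in\N_0^N$ for $x\notin\cQ$, and $\cS$ is finite.
\end{proposition}

\begin{proof}
The orbit $\Ad(\K)\mu$ is compact, so \eqref{eq:hol} shows that $\cO_x$ is non-empty and compact. By \eqref{eq:lie}, $\cO_x\cap\R^N=\{w\mu:w\in\cW_x\}$.

Let $\zeta\in\R^N$ be regular, that is, annihilated by no root, and let $\eta$ maximize $(\zeta,\cdot)_A$ on $\cO_x$. The element $g_0=\exp(2\pi\ii(\mu-\sigma))=\exp(2\pi\ii\eta)$ commutes with both $\zeta$ and $\eta$. Hence it commutes with $T=[\eta,\zeta]\in\mathfrak k$, and so $\Ad(e^{tT})\eta\in\cO_x$ for all $t\in\R$. Differentiating at $t=0$, we find
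\[
0=(\zeta,[T,\eta])_A=(T,T)_A .
\]
The form is definite on $\mathfrak k$, so $T=0$. Since $\zeta$ is regular, $\eta\in\R^N$. This proves $\cW_x\ne\emptyset$ and \eqref{eq:convex} for regular $\zeta$. The general case follows by continuity.

If $x\notin\cQ$, then $\mu-w\mu\in\Z^N$ for all $w$, and therefore $\sigma(x)\in\N_0^N$. As the total mass is finite, so is $\cS$.
\end{proof}

\section{Analysis of the energy}\label{sec:3}

Proposition \ref{prop:quant} determines the local masses only modulo $\Z^N$. To control the sign of the integer part, we estimate the Dirichlet energy from below. We start with an inequality in one variable.

\begin{lemma}\label{lem:ray}
Let $\mu\in\R^N$ satisfy $(A\mu)_j>0$ for all $j$. Let $y,\xi:[s_1,s_2]\to\R^N$ be Lipschitz functions with
\[
\xi(s_1)=0,\qquad|\mu-\xi|_A\le|\mu|_A,\qquad|\xi_j'|\le C_0e^{y_j}\quad(j=1,\dots,N).
\]
Put $\tau=\mu-A^{-1}y'$. For every $\eps>0$ there is $C_\eps$, depending only on $\eps,A,\mu,C_0$, such that
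\[
(1+\eps)\int_{s_1}^{s_2}|\tau|_A^2\,ds\ge-2\sum_jd_j\,y_j(s_2)\,\xi_j(s_2)-C_\eps\Big(1+\sum_j\int_{s_1}^{s_2}e^{2y_j}ds\Big).
\]
\end{lemma}

\begin{proof}
The second hypothesis says that $|\xi|_A^2\le2(\mu,\xi)_A$. Hence
\[
|\tau|_A^2\ge2(\tau,\xi)_A-|\xi|_A^2\ge2(\tau-\mu,\xi)_A=-2\sum_jd_jy_j'\xi_j .
\]
Integrating by parts, we get
\begin{equation}\label{eq:calib}
\int|\tau|_A^2\ge-2\sum_jd_jy_j(s_2)\xi_j(s_2)-C\sum_j\int|y_j|e^{y_j}.
\end{equation}
It remains to absorb the last term. Let $\chi(t)=|t|e^t$ for $t<0$ and $\chi(t)=0$ for $t\ge0$. Then $|t|e^t\le\chi(t)+e^{2t}$ and $\int_\R\chi=1$. Since $(A\mu)_j=y_j'+(A\tau)_j$, for any $\delta>0$ we have
\[
(A\mu)_j\int\chi(y_j)=\int\chi(y_j)y_j'+\int\chi(y_j)(A\tau)_j\le1+\delta\int|\tau|_A^2+\frac C\delta\int\chi(y_j)^2 .
\]
Because $\chi(t)\to0$ as $t\to-\infty$, there is $C_\delta$ with $\frac C\delta\chi(t)^2\le\frac12(A\mu)_j\chi(t)+C_\delta e^{2t}$ for all $t$. It follows that
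\[
\frac12(A\mu)_j\int\chi(y_j)\le1+\delta\int|\tau|_A^2+C_\delta\int e^{2y_j}.
\]
We insert this in \eqref{eq:calib} and take $\delta$ small.
\end{proof}

We return to the sequence of Section \ref{sec:2}.

\begin{proposition}\label{prop:energy}
Assume that $L_k:=\max_i\log Z_i^k\to+\infty$ and that $L_k^{-1}\log Z_i^k\to\kappa_i$ for each $i$. Then, for every $x\in\Sigma$ and every neighborhood $U$ of $x$,
\[
\liminf_{k\to\infty}\frac1{2L_k}\int_U|\nabla A^{-1}u^k|_A^2\,dv_g\ \ge\ \varrho(x)\min_{w\in\cW_x}\sum_id_i\kappa_i(\mu_x-w\mu_x)_i .
\]
\end{proposition}

\begin{proof}
Denote the minimum on the right by $M$. Take $s_1,s_2$ from Lemma \ref{lem:hol} and $\eta$ from \eqref{eq:P}, and put
\[
\xi(s,\theta)=\mu-\Pi\eta(s,\theta).
\]
We check the hypotheses of Lemma \ref{lem:ray} on each ray. Clearly $\xi(s_1,\theta)=0$ and $|\mu-\xi|_A\le|\eta|_A=|\mu|_A$. Moreover,
\[
\pa_s\xi=\Pi[X,\eta]=\frac12\sum_je^{y_j}\,\Pi[E_j-F_j,\eta],
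\]
since the bracket of $\eta$ with an element of the Cartan subalgebra has no Cartan component. By the root space decomposition, $\Pi[E_j-F_j,\eta]$ is a multiple of $H_j$. Hence $|\pa_s\xi_j|\le C_0e^{y_j}$.

By \eqref{eq:y}, we have $\tau=-\frac12\pa_sA^{-1}(u+b)$. We apply Lemma \ref{lem:ray}, integrate in $\theta$, and use the bound on the masses together with \eqref{eq:trace}. Since $\xi$ is bounded, this gives
\begin{equation}\label{eq:integrated}
\frac{1+\eps}4\int_{\B_{e^{s_2}}}|\nabla A^{-1}(u+b)|_A^2\ge L_k\int_0^{2\pi}\sum_jd_j\kappa_j\xi_j(s_2,\theta)\,d\theta-o(L_k)-C_\eps .
\end{equation}
By \eqref{eq:hol} and compactness of the orbit, the distance from $\eta(s_2,\theta)$ to $\cO_x$ tends to zero uniformly in $\theta$. So \eqref{eq:convex}, with $\zeta=A^{-1}\kappa$, yields
\[
\sum_jd_j\kappa_j\xi_j(s_2,\theta)=(\zeta,\mu-\eta(s_2,\theta))_A\ge M-o(1).
\]
Thus the right-hand side of \eqref{eq:integrated} is at least $(2\pi M-o(1))L_k$. For large $k$ the disc $\B_{e^{s_2}}$ corresponds to a subset of $U$, counted twice if $x\in\pa\Sigma$. Therefore the left-hand side is at most
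\[
\frac{(1+\eps)^2}4\cdot\frac{4\pi}{\varrho(x)}\int_U|\nabla A^{-1}u|_A^2\,dv_g+C_\eps .
\]
We divide by $L_k$, and let first $k\to\infty$ and then $\eps\to0$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:PS}]
After passing to a subsequence, one of the following two cases occurs.

\medskip
\noindent{\bf Case I.} $L_k=\max_i\log Z_i^k\to+\infty$.

We may assume $L_k^{-1}\log Z_i^k\to\kappa_i\in[0,1]$, with $\max_i\kappa_i=1$. For $p\in\cQ$, choose $w_p\in\cW_p$ attaining the minimum in Proposition \ref{prop:energy}, and put
\[
\rho^*=\sum_{p\in\cQ}\varrho(p)(\mu_p-w_p\mu_p).
\]
Let $i$ be any index with $\kappa_i>0$. Then $Z_i^k\to\infty$, so $\rho_i=\sum_x\varrho(x)\sigma_i(x)$ by Lemma \ref{lem:BM}(b). By Proposition \ref{prop:quant} and the definition of $\cW_p$,
\[
\rho_i=\rho_i^*+\varrho_0m_i\qquad\text{for some }m_i\in\Z .
\]
Since $\rho_i\notin\Gamma_i$, we must have $m_i\le-1$. If $\cQ=\emptyset$, this contradicts $\rho_i>0$. Otherwise, we apply Proposition \ref{prop:energy} in disjoint neighborhoods of the points of $\cQ$. The term of $J_{\beta,\rho^k}$ containing $\beta$ is bounded by \eqref{eq:basic}, so
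\[
\liminf_{k\to\infty}\frac{J_{\beta,\rho^k}(u^k)}{L_k}\ge\sum_id_i\kappa_i(\rho_i^*-\rho_i)\ge\varrho_0\sum_id_i\kappa_i>0 .
\]
This contradicts the upper bound on the energy. Hence Case I is impossible.

\medskip
\noindent{\bf Case II.} $Z^k_i\to Z_i\in(0,\infty)$ for all $i$.

If the energy is bounded above, then \eqref{eq:basic} shows that $u^k$ is bounded in $\cH$. Lemma \ref{lem:BM}(c) then completes the proof.

It remains to treat $\cQ=\emptyset$ without an energy bound. By Lemma \ref{lem:BM}(c), it suffices to show that $\cS=\emptyset$. We argue as in \cite{BMan}. Suppose that $x\in\cS$, and work in the chart \eqref{eq:local}, so small that it contains no other point of $\cS$. Since $\sigma\in\N_0^N\setminus\{0\}$ and $(\sigma,\sigma)_A>0$, the set
\[
\mathcal I=\{i:(A\sigma)_i\ge1\}
\]
is not empty, and $(A\sigma)_j\le0$ for $j\notin\mathcal I$.

By \eqref{eq:basic}, we may assume that $v^k\to v$ and $\phi^k\to0$ in $L^2$ and almost everywhere. By Lemma \ref{lem:BM}(a), $\sff_i^k$ converges in $L^1_{loc}$ away from the origin to the integrable function
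\[
\sff_i=Z_i^{-1}|z|^{-2(A\sigma)_i}e^{b_i+(At)_i},\qquad\text{where }t=v+2\sigma\log|z| .
\]
We have $-\Delta t_j=\sff_j-R_j$ across the origin, with $0\le\sff_j\in L^1$ and $R_j\in L^2$. Hence, near the origin, $t_j\ge-C$ and $e^{|t_j|}\in L^s$ for every $s<\infty$ \cite{BrM}. For $j\notin\mathcal I$ it follows that $\sff_j\in L^2$, so $t_j$ is bounded near the origin.

The submatrix $(a_{ij})_{i,j\in\mathcal I}$ is a direct sum of Cartan matrices, so its inverse has non-negative entries. Thus there are $\vartheta_i\ge0$, $i\in\mathcal I$, with $\sum\vartheta_i=1$ and $\sum_{i\in\mathcal I}\vartheta_ia_{ij}\ge0$ for all $j\in\mathcal I$. Near the origin we obtain
\[
\sum_{i\in\mathcal I}\vartheta_i\sff_i\ge\prod_{i\in\mathcal I}\sff_i^{\vartheta_i}\ge\frac1{C|z|^{2}} .
\]
This contradicts the integrability of the $\sff_i$.
\end{proof}

\section{Non-compact Palais--Smale sequences}\label{sec:4}

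We prove Theorem \ref{thm:sharp} by superposing singular Liouville bubbles at separated scales. Towers of this kind were used to construct exact solutions in \cite{MPW,HZ}. Below, $t\to0^+$, $L=\log(1/t)$, and $\eps$ denotes a small positive constant that may change from line to line.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\emph{Step 1. The scales.} Let $\mathcal C=\{\zeta:(A\zeta)_i>0\text{ for all }i\}$ be the open Weyl chamber. It contains every $\mu_x$. Choose $\zeta_0\in\mathcal C$ generically, so that none of the rays $\{\zeta_0+\tau w_x\mu_x:\tau\ge0\}$, $x\in X$, meets two reflecting hyperplanes at the same point.

Fix $x\in X$ and omit it from the notation. Let $D(\tau)$ be the unique point of $\overline{\mathcal C}$ in the $W$-orbit of $\zeta_0+\tau w\mu$. The path $D$ is continuous and piecewise linear. Its derivative lies in $W\mu$, equals $w\mu$ near $\tau=0$, and equals $\mu$ for large $\tau$. The path touches $\pa\mathcal C$ at finitely many times $0<\tau_1<\dots<\tau_n$. At $\tau_l$ exactly one component $(AD)_{i_l}$ vanishes, and $D'$ is reflected:
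\[
D'(\tau_l+)-D'(\tau_l-)=\alpha_lH_{i_l},\qquad\alpha_l=(AD'(\tau_l+))_{i_l}>0 .
\]
Put
\[
S(\tau)=\mu-D'(\tau)=\sum_{\tau_l>\tau}\alpha_lH_{i_l},\qquad\text{so that }S(0)=\mu-w\mu .
\]
Since $|D'|_A=|\mu|_A$, we have $|S|_A^2=-2(S,D')_A$. Since $(H_{i_l},D(\tau_l))_A=0$, it follows that
\begin{equation}\label{eq:balance}
\int_0^\infty|S|_A^2\,d\tau=-2\sum_l\alpha_l\big(H_{i_l},D(\tau_l)-\zeta_0\big)_A=2(S(0),\zeta_0)_A .
\end{equation}

\emph{Step 2. The approximate solution.} Take disjoint charts at the points of $X$ as in Section \ref{sec:2}. In each of them, let $\chi_x$ be a radial cut-off function equal to $1$ near the center. Let $\lambda_l=\ell_lt^{\tau_l}$, with constants $\ell_l>0$ to be chosen, and put
\[
U_l=-\log\big(\lambda_l^{2\alpha_l}+|z|^{2\alpha_l}\big),\qquad B_l=-\Delta U_l=\frac{4\alpha_l^2\lambda_l^{2\alpha_l}|z|^{2\alpha_l-2}}{(\lambda_l^{2\alpha_l}+|z|^{2\alpha_l})^2}.
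\]
The integral of $B_l$ over $\R^2$ is $4\pi\alpha_l$. Define
\[
v^t=\sum_{x\in X}\Big(\varrho(x)G(\cdot,x)S_x(0)+\chi_x\sum_l\big(U_l+2\alpha_l\log|z|\big)H_{i_l}\Big),\qquad u^t=A\Big(v^t-\int_\Sigma v^tdv_g\Big).
\]
Near $x$, the function $v^t$ equals $\sum_lU_lH_{i_l}$ plus a Lipschitz function independent of $t$. The functions $U_l+2\alpha_l\log|z|$ are $O(t^\eps)$ in $L^2$, and in $C^2$ on the support of $\nabla\chi_x$. Hence the mean of $v^t$ is $O(t^\eps)$, and, with the Neumann condition,
\begin{equation}\label{eq:approx}
(-\Delta_g+\beta)v_i^t=\tilde f_i-\rho_i+O_{L^2}(t^\eps),\qquad\tilde f_i=\sum_{x\in X}\chi_xe^{-\varphi}\sum_{l:\,i_l=i}B_l .
\end{equation}

\emph{Step 3. The gradient.} Let $\hat f_i=t^{2(A\zeta_0)_i}V_ie^{(Av^t)_i}$. Near $x\in X$,
\begin{equation}\label{eq:product}
e^\varphi\hat f_i=t^{2(A\zeta_0)_i}\,\Theta_i(z)\,|z|^{2\gamma_i}\prod_l\big(\lambda_l^{2\alpha_l}+|z|^{2\alpha_l}\big)^{-a_{ii_l}},
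\end{equation}
where $\Theta_i$ is positive, Lipschitz and independent of $t$. In particular,
\begin{equation}\label{eq:tropical}
|z|^2\hat f_i\simeq t^{2(AD(\tau))_i}\qquad\text{on }|z|=t^\tau .
\end{equation}
Fix a small $\delta>0$ and consider the annuli $\mathcal A_l=\{t^{\tau_l+\delta}\le|z|\le t^{\tau_l-\delta}\}$. On $\mathcal A_l$, up to relative errors $O(t^\eps)$, we may replace $\Theta_i$ by $\Theta_i(0)$ in \eqref{eq:product}. Likewise we may replace $\lambda_m^{2\alpha_m}+|z|^{2\alpha_m}$ by $|z|^{2\alpha_m}$ for $m>l$, and by $\lambda_m^{2\alpha_m}$ for $m<l$. For $i=i_l$, the resulting power of $|z|$ is $2(AD'(\tau_l+))_i-2=2\alpha_l-2$. Therefore
\[
e^\varphi\hat f_{i}=(1+O(t^\eps))\,\frac{\Theta_{i}(0)}{4\alpha_l^2\,\ell_l^{2\alpha_l}}\Big(\prod_{m<l}\ell_m^{-2\alpha_ma_{ii_m}}\Big)B_l\qquad\text{on }\mathcal A_l,\quad i=i_l .
\]
The powers of $t$ cancel here because $(AD(\tau_l))_{i_l}=0$. We choose $\ell_1,\ell_2,\dots$ successively so that the constant in front of $B_l$ equals $1$.

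Outside the annuli $\mathcal A_l$ with $i_l=i$, we have $(AD(\tau))_i\ge\eps(1+\tau)$. Away from $X$, we have $\hat f_i\le Ct^\eps V_i$. By \eqref{eq:tropical}, the integral of $\hat f_i$ over these regions is $O(t^\eps)$. The integral of $B_l$ outside $\mathcal A_l$ is also $O(t^\eps)$. We conclude that
\begin{equation}\label{eq:L1close}
\|\hat f_i-\tilde f_i\|_{L^1}=O(t^\eps),\qquad\int_\Sigma\hat f_i\,dv_g=\rho_i+O(t^\eps).
\end{equation}
Thus $f_i=\rho_iV_ie^{u_i^t}/\int_\Sigma V_ie^{u_i^t}dv_g$ satisfies $\|f_i-\tilde f_i\|_{L^1}=O(t^\eps)$. Both $f_i$ and $\tilde f_i$ are $O(t^{-C})$ in some fixed $L^{q_0}$ with $q_0>1$. By interpolation, $f_i-\tilde f_i\to0$ in $L^q$ for some $q>1$, and hence in $(H^1)^*$. Together with \eqref{eq:approx}, this gives $J'_{\beta,\rho}(u^t)\to0$.

\emph{Step 4. The energy.} By \eqref{eq:L1close},
\[
\sum_id_i\rho_i\log\int_\Sigma V_ie^{u_i^t}dv_g=2L(\rho,\zeta_0)_A+O(1).
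\]
On a fixed disc, $\nabla U_l$ is bounded in $L^1$, and $\int\nabla U_l\cdot\nabla U_m=8\pi\alpha_l\alpha_mL\min(\tau_l,\tau_m)+O(1)$. Using \eqref{eq:balance}, we find
\[
\frac12\int_\Sigma|\nabla v^t|_A^2\,dv_g=L\sum_{x\in X}\varrho(x)\int_0^\infty|S_x|_A^2\,d\tau+O(1)=2L(\rho,\zeta_0)_A+O(1).
\]
Since $v^t$ is bounded in $L^2$, it follows that $J_{\beta,\rho}(u^t)=O(1)$. Since $(\rho,\zeta_0)_A>0$, we also have $\|u^t\|_{\cH}\to\infty$. This proves the first assertion.

For the second, let $c=\varrho_0m+\sum_p\varrho(p)(\mu_p-w_p\mu_p)_i>0$. At a point $x\notin\cQ$, the $j$-th simple reflection gives $\mu_x-w_x\mu_x=H_j$. Let $X$ consist of $\cQ$, of $m$ further points with $\varrho(x)=\varrho_0$ carrying the $i$-th simple reflection, and of one more point carrying the $j$-th simple reflection for each $j\ne i$. Then $\rho\in\R^N_{>0}$ and $\rho_i=c$.
\end{proof}

Corollary \ref{cor:MF} follows at once. For $N=1$ and $d_1=1$, its functional is $2J_{\beta,\lambda/2}$, and $\mu_p-w\mu_p\in\{0,1+\gamma_1(p)\}$.

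\begin{remark}\label{rem:energy}
The energy bound in Theorem \ref{thm:PS} cannot be dropped when $\cQ\ne\emptyset$. Let $N=1$, $\pa\Sigma=\emptyset$ and $\cQ=\{p\}$, and suppose that $\gamma=\gamma_1(p)>1$ is not an integer. Then $\rho=4\pi\gamma\notin\Gamma$. Put $\alpha=\gamma-1$, and repeat Step 2 with the two bubbles
\[
U_1=-\log\big((\ell_1t)^{2\alpha}+|z|^{2\alpha}\big),\qquad U_2=-\log\big((\ell_2t^{\alpha+2})^2+|z-t^2|^2\big).
\]
That is, let $v^t=4\pi\gamma G(\cdot,p)+\chi_p(U_1+U_2+2\gamma\log|z|)$ and $\hat f=t^{2\alpha}V_1e^{2v^t}$. Near $p$ we have $e^\varphi\hat f=t^{2\alpha}\Theta|z|^{2\gamma}e^{2U_1+2U_2}$.

Fix $0<\delta<\frac12\min(1,\alpha)$. For suitable $\ell_1,\ell_2$, this function equals $-(1+O(t^\eps))\Delta U_1$ on $\{t^{1+\delta}\le|z|\le t^{1-\delta}\}$, and $-(1+O(t^\eps))\Delta U_2$ on $\{|z-t^2|\le t^{2+\delta}\}$. The integral of $\hat f$ outside these two sets is $O(t^{2\alpha\delta}+t^{2\alpha-2\delta})$. Hence \eqref{eq:L1close} holds, and $J'_{\beta,\rho}(u^t)\to0$ as in Step 3. Moreover $\int_\Sigma V_1e^{u^t}dv_g\to\infty$, so $\|u^t\|_{\cH}\to\infty$.

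By Theorem \ref{thm:PS}, $J_{\beta,\rho}(u^t)\to+\infty$ along this family. In contrast, for $\beta=0$ the set of exact solutions at this value of $\rho$ is compact \cite{BT}.
\end{remark}

\end{document}
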